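# Schwarzschild's criterion for compressible viscous surface waves in an infinite layer

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider a layer of viscous compressible fluid under gravity, in two or three dimensions, with a no-slip bottom and a free top without surface tension. The fluid is not isentropic: its entropy is transported without diffusion. We prove that a hydrostatic state is nonlinearly asymptotically stable if its squared buoyancy frequency is positive, and nonlinearly unstable if this quantity is negative somewhere. The stability theorem covers small perturbations that respect the boundary invariants of the flow and a mass condition, in particular all small velocity perturbations. We obtain decay rates and show that a boundary layer forms in large time. The criterion also holds between two rigid walls.

## 1. Introduction

### 1.1. Formulation in Eulerian coordinates

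Let $n\in\{1,2\}$ and $\Omega(t)=\{(x,z)\in\mathbb R^n\times\mathbb R:\ 0<z<1+\eta(t,x)\}$. The density $\rho$, the entropy $S$ and the velocity $U=(u,w)\in\mathbb R^n\times\mathbb R$ satisfy
$$
\begin{cases}
\partial_t\rho+\operatorname{div}(\rho U)=0,\qquad \partial_tS+U\cdot\operatorname{grad}S=0&\text{in }\Omega(t),\\
\rho(\partial_tU+U\cdot\operatorname{grad}U)+\operatorname{grad}p=\operatorname{div}\mathbb S(\operatorname{grad}U)-g\rho\,\mathbf e&\text{in }\Omega(t),\\
\mathbb S(\operatorname{grad}U)\mathbf n=(p-p_{\rm atm})\mathbf n,\qquad \partial_t\eta+u\cdot\nabla\eta=w&\text{on }z=1+\eta,\\
U=0&\text{on }z=0.
\end{cases}\tag{1.1}
$$
Here $g>0$, $\mathbf e$ is the upward unit vector, $\mathbf n$ is the normal and $\nabla=\nabla_x$. The pressure $p=P(\rho,S)$ is smooth, with $\partial_\rho P>0$. The viscous stress is
$$\mathbb S(G)=\mu\big(G+G^T-\tfrac23(\operatorname{tr}G)I\big)+\mu'(\operatorname{tr}G)I,\qquad \mu>0,\ \mu'\ge0 .$$
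Heat conduction and viscous heating are neglected, as in the meteorological model with transported potential temperature [8]. One may also read $S$ as a salinity.

### 1.2. Steady states

A hydrostatic state is a pair $\bar\rho>0$, $\bar S$, smooth on $[0,1]$, for which $\bar p=P(\bar\rho,\bar S)$ satisfies $\bar p'=-g\bar\rho$ and $\bar p(1)=p_{\rm atm}$. Its sound speed, bulk modulus and squared buoyancy frequency are given by
$$c^2=\partial_\rho P(\bar\rho,\bar S),\qquad K=\bar\rho c^2,\qquad \mathcal N^2=-\frac{g\bar\rho'}{\bar\rho}-\frac{g^2}{c^2}=\frac gK\,\partial_SP(\bar\rho,\bar S)\,\bar S'.\tag{1.2}$$
Schwarzschild's criterion [21] predicts stability when $\mathcal N^2>0$ and convection when $\mathcal N^2<0$. An isothermal ideal gas has $\mathcal N^2>0$. Isentropic states lie exactly on the threshold $\mathcal N^2\equiv0$.

### 1.3. Known results

The study of viscous surface waves in a layer goes back to Beale [1]. For a homogeneous incompressible fluid without surface tension, decaying global solutions were constructed by Guo and Tice [15], Wang [23] and Gui [10]. For barotropic gases, Jang, Tice and Wang [16] treated periodic layers. Gui and Zhang [11] treated the infinite layer, with minimal normal regularity and a low-frequency assumption, which Sun and Wang [22] removed. None of these works allows a continuous stratification by a transported quantity.

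For a viscous gas without heat conduction between rigid walls, Guidoboni and Padula [12] proved linear stability under Schwarzschild's condition. Jiang [17] proved nonlinear instability in fixed domains when the condition is violated, and recorded the nonlinear stability as an open problem. His system retains viscous heating.

Asymptotic stability of a non-diffusive stratification is known for several incompressible models in fixed domains. These include the porous medium equation [6], the Boussinesq system with velocity damping [3] and the primitive equations [7]. The closest to our problem is the two-dimensional Stokes–transport system with no-slip walls, studied by Dalibard, Guillod and Leblond [5] and by Park [20]. Their perturbations vanish on the walls together with their normal derivatives. The boundary layers of width $t^{-1/4}$ that also occur below were discovered in [5].

### 1.4. Our goal

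We prove both halves of Schwarzschild's criterion for (1.1). To our knowledge, this is the first nonlinear asymptotic stability theorem under Schwarzschild's condition for a compressible flow without entropy diffusion, with either a free or a rigid boundary.

The difficulty is that an internal mode with horizontal frequency $k$ and vertical frequency $l\gg|k|$ is damped only at the rate $|k|^2/l^4$. Boundary layers form, and the velocity gradient decays only like $t^{-1}$. This is not integrable, whereas the Lagrangian method of [10, 11] rests on time integrability. We use three devices instead.

1. In coordinates that follow only the vertical motion of the isentropes, the accumulated horizontal shear never occurs as a coefficient.
2. An elementary resolvent estimate gives the rate $t^{-1}$ without logarithmic loss.
3. At top order, the pressure and the thickness of the isentropic layers obey dual time-weighted estimates. With these, the rate $t^{-1}$ yields polynomial growth of the highest energy.

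Coupling low-order decay to a high-order energy is the scheme of Klainerman and Ponce [18], and of [15] for surface waves. Isentropic coordinates are classical in meteorology; see [2, 9] for their use in well-posedness theory.

### 1.5. Formulation in isentropic coordinates

Let $y\in[0,1]$ be a label carried by the flow, with $S=\bar S(y)$. Write its level sets as $z=y+h(t,x,y)$, with $h|_{y=0}=0$ and $h|_{y=1}=\eta$. The domain becomes $\Omega=\mathbb R^n\times(0,1)$, with top $\Sigma$ and bottom $\Sigma_b$. Set
$$\partial=\partial_y,\quad D=(\nabla,\partial),\quad J=1+\partial h,\quad D^h=(\nabla-J^{-1}\nabla h\,\partial,\ J^{-1}\partial),\quad \mathcal T=\partial_t+u\cdot\nabla .$$
Let $\pi=p-\bar p(y)$. For small $\pi$, the density is a smooth function of $(y,\pi)$, and (1.1) reads
$$
\begin{cases}
\mathcal Th=w,\qquad \mathcal T\log(\rho/\bar\rho)=-D^h\cdot U&\text{in }\Omega,\\
\rho\,\mathcal TU+D^hp=D^h\cdot\mathbb S(D^hU)-g\rho\,\mathbf e&\text{in }\Omega,\\
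(\mathbb S(D^hU)-\pi I)(-\nabla h,1)=0\ \text{ on }\Sigma,\qquad U=0&\text{on }\Sigma_b .
\end{cases}\tag{1.3}
$$
We also use
$$\zeta=(Dh,\pi),\qquad s=J\rho/\bar\rho-1,\qquad q=\pi+g\bar\rho h,\qquad \psi=\partial\pi+g\bar\rho s .$$
Thus $s$ is the relative excess of mass between neighbouring isentropes, $q$ is the Eulerian pressure perturbation to first order, and $\psi$ is the hydrostatic imbalance.

### 1.6. Our results

Let $\hat f(k,y)$ be the Fourier transform in $x$, and let $\Lambda=\langle\nabla\rangle$. For a space $B$ of functions of $y\in(0,1)$, put
$$\|f\|_{m,B}=\big\|\langle k\rangle^m\|\hat f(k)\|_B\big\|_{L^2_k},\qquad |f|_{m,B}=\big\|\langle k\rangle^m\|\hat f(k)\|_B\big\|_{L^1_k}.$$
We omit $B$ when $B=L^2$. As in [11], we work in the spaces $H^{j,m}=\Lambda^{-m}H^j(\Omega)$. For a time interval $I$, set
$$\|U\|_{\mathbb E^m(I)}=\|U\|_{L^\infty H^{1,m}\cap L^2H^{2,m}}+\|U_t\|_{L^2H^{0,m}},\qquad \|\zeta\|_{\mathbb K^m(I)}=\|\zeta\|_{L^\infty H^{1,m}}+\|\zeta_t\|_{L^\infty H^{0,m}},$$
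$$Z_m(I)=\|U\|_{\mathbb E^m(I)}+\|\zeta\|_{\mathbb K^m(I)},\qquad E_m(t)=\|(U,\zeta)(t)\|_{H^{1,m}} .$$

#### 1.6.1. Local well-posedness

**Theorem 1.1.** *For every integer $N\ge3$ there is $\varepsilon_0>0$ with the following property. If $U_0,h_0$ vanish on $\Sigma_b$, $E_N(0)<\infty$ and $E_3(0)\le\varepsilon_0$, then (1.3) has a unique solution on $[0,2]$ with $Z_N([0,2])<\infty$. It satisfies $Z_m([0,2])\lesssim E_m(0)$ for $3\le m\le N$.*

#### 1.6.2. Global well-posedness and stability

Throughout, $T=1+t$. For $t\ge1$ and $I_t=[t-1,t]$, define
$$
\begin{aligned}
\mathcal P_m(t)=\sup_{I_t}\Big\{&\sum_{j=0}^2T^{\frac{3-2j}8}\|s\|_{m,H^j}+T^{\frac12}\|(h,\pi)\|_{m,L^\infty}+T^{\frac38}\|(h,\pi)\|_{m,H^1}+T^{\frac58}|(h,\pi)|_m\\
&+T^{\frac34}|q|_m+T^{\frac78}\|\nabla q\|_m+T^{\frac{13}{12}}|U|_{m,L^\infty}\Big\}\\
+\Big\|\,&T\|U\|_{m,W^{1,\infty}}+T^{\frac78}\big(\|U\|_{m,H^2}+\|(U_t,\psi)\|_m\big)\Big\|_{L^2(I_t)} .
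\end{aligned}\tag{1.4}
$$

**Theorem 1.2 (Stability).** *There is an absolute integer $N$ for which the following holds. Assume $\min_{[0,1]}\mathcal N^2>0$. Let $U_0$ and $(\xi_0,h_0)$ be maps $\Omega\to\mathbb R^n\times\mathbb R$ vanishing on $\Sigma_b$, and let*
$$\rho_0=\bar\rho\,\frac{1-\nabla\cdot\xi_0}{1+\partial h_0},\qquad\text{that is,}\qquad s_0=-\nabla\cdot\xi_0 .\tag{1.5}$$
*If $\varepsilon=\|U_0\|_{H^{1,N}}+\|(\xi_0,h_0)\|_{H^{2,N}}$ is sufficiently small, the solution of (1.3) is global, and*
$$\sup_{t\ge1}\mathcal P_6(t)+\sup_{t\ge0}\big(E_3(t)+T^{-3/2}E_{N-1}(t)\big)\lesssim\varepsilon .$$
*In Eulerian variables, with $\bar\rho,\bar S$ extended smoothly beyond $z=1$, this gives*
$$\|\eta\|_{W^{1,\infty}}+\|(\rho-\bar\rho,S-\bar S)\|_{L^\infty}\lesssim\varepsilon T^{-\frac12},\qquad \|S-\bar S\|_{W^{1,\infty}}\lesssim\varepsilon T^{-\frac14},\qquad \|U\|_{L^\infty}\lesssim\varepsilon T^{-\frac{13}{12}} .$$
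*In particular, every fluid particle converges to a final position.*

**Theorem 1.3 (Boundary layer).** *There is $C_1$ such that, if the data in Theorem 1.2 satisfy $\|\partial s_0-\Delta_xh_0\|_{L^2(\Sigma)}>C_1\varepsilon^2$, then for large $t$*
$$\|s(t)\|_{0,H^j}\sim t^{(2j-3)/8},\qquad j=0,1,2,$$
*with constants depending on the data.*

So the rates for $s$ are optimal, each vertical derivative costs $t^{1/4}$, and $\partial^2s$ is unbounded in $L^2$.

#### 1.6.3. Instability and other geometries

**Theorem 1.4 (Instability).** *Assume $\min_{[0,1]}\mathcal N^2<0$. There are $\delta_0>0$, a field $U_0\in\bigcap_jH^j(\Omega)$ vanishing on $\Sigma_b$, and a sequence $\varepsilon_i\to0$, such that each solution with data $(U,h,\pi)=(\varepsilon_iU_0,0,0)$ satisfies $E_3(t)>\delta_0$ at some time.*

**Theorem 1.5.** *Theorems 1.2 and 1.4 remain true if $\mathbb R^n$ is replaced by $\mathbb T^n$. They also remain true, over $\mathbb R^n$ or $\mathbb T^n$, if the top is a rigid no-slip wall and the data $U_0,\xi_0,h_0$ vanish on both walls.*

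**Remark 1.1.** The hypotheses say that $S$ has its equilibrium values on both boundaries and that $s=0$ on the bottom. These conditions are necessary for the convergence in Theorem 1.2. Indeed, $S$ and $s$ are frozen on the bottom, and the values of $S$ on the free surface stay on it. Apart from this, (1.5) is a low-frequency condition. On $\mathbb T^n$ it says that each isentropic layer has its equilibrium mass.

**Remark 1.2.** Any small smooth displacement of the equilibrium that fixes the bottom and carries mass and entropy along gives admissible data. Let $x\mapsto x-\chi(x,y)$ be the inverse of its horizontal part on the level $y$. Then $s_0=\det(I-\nabla\chi)-1$, which is the horizontal divergence of a field vanishing on $\Sigma_b$.

**Remark 1.3.** Theorem 1.5 answers the stability question of [12, 17] in layers, for transported entropy and admissible data. We do not treat viscous heating, which destroys the invariants of Remark 1.1, nor the marginal case $\min\mathcal N^2=0$. The number $N$ of tangential derivatives is large and has not been optimized.

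### 1.7. Plan of the paper

Section 2 rewrites (1.3) as a forced linear system. Section 3 collects the tools and proves Theorem 1.1. Section 4 bounds the high-order norms, Section 5 proves the linear decay, and Section 6 estimates the nonlinear terms. Theorems 1.2 and 1.3 are proved in Section 7, and Theorems 1.4 and 1.5 in Section 8.

### 1.8. Notations

Constants may depend on $N$, the equilibrium and the physical parameters. A vector field is written $\varphi=(\varphi',\varphi_z)$, and $\operatorname{Div}\varphi=\nabla\cdot\varphi'+\partial\varphi_z$. We write $O(1)$ for a smooth tensor-valued function of $(y,\zeta)$, and $O(\zeta)$ for one that vanishes at $\zeta=0$. The norm of $L^\infty(\Omega)$ is $\|\cdot\|_\infty$, and that of $L^2(0,1)$ is $\|\cdot\|$. The inner product of $\|\cdot\|_m$ is $\langle\cdot,\cdot\rangle_m$. Finally, $\mathcal H=\{\varphi\in H^1(\Omega):\varphi|_{\Sigma_b}=0\}$.

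## 2. Linearized form of the system in isentropic coordinates

### 2.1. Equations for the new unknowns

The first line of (1.3) gives
$$\mathcal TDh=Dw-Du\cdot\nabla h,\qquad \mathcal T\zeta=O(1)DU,\qquad \mathcal Tq=-K\Big(\operatorname{Div}U-\frac{g}{c^2}w\Big)+O(\zeta)DU .\tag{2.1}$$
Since $JD^h\cdot U=J\nabla\cdot u+\mathcal TJ$, it also gives
$$s_t+\nabla\cdot\big((1+s)u\big)=0 .\tag{2.2}$$
Note that $s=O(\zeta)$, and that $\partial h$ is a smooth function of $(y,s,\pi)$ vanishing at $s=\pi=0$. Put
$$r=s-\partial h=J(\rho/\bar\rho-1)=O(1)\pi .$$
From $r=J\pi/K+O(1)\pi^2$ and $\pi=q-g\bar\rho h$ we obtain
$$\mathfrak n:=s-\partial h-\frac\pi K=\partial\mathfrak n_1+\mathfrak n_2,\qquad \mathfrak n_1=-\frac{gh^2}{2c^2},\qquad \mathfrak n_2=\frac{q\,\partial h}K+\Big(\frac g{2c^2}\Big)'h^2+O(1)\pi^2 .\tag{2.3}$$

### 2.2. The momentum equation

A direct computation shows that
$$J(D^hp+g\rho\mathbf e)=\big(J\nabla q+g\bar\rho r\nabla h-\psi\nabla h,\ \psi\big).$$
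By Piola's identity, $JD^h\cdot\mathbb S(D^hU)=\operatorname{Div}(\mathbb S(DU)+F_1)$, where $F_1=O(\zeta)DU$ and $(\mathbb S(DU)+F_1)\mathbf e=\mathbb S(D^hU)(-\nabla h,1)$. Hence
$$\bar\rho U_t-\operatorname{Div}\mathbb S(DU)+(\nabla q,\psi)=\operatorname{Div}F_1+F_0,\qquad \big(\mathbb S(DU)\mathbf e-\pi\mathbf e\big)\big|_\Sigma=\mathfrak b,\tag{2.4}$$
with
$$F_0=-\bar\rho sU_t-\bar\rho(1+s)u\cdot\nabla U-\big(\partial h\nabla q+g\bar\rho r\nabla h-\psi\nabla h,\ 0\big),\qquad \mathfrak b=-F_1\mathbf e-(\pi\nabla h,0).$$
The vertical component of the boundary condition yields
$$\pi=O(1)DU,\qquad\text{hence}\qquad \mathfrak b=O(\zeta)DU\qquad\text{on }\Sigma .\tag{2.5}$$

For $\varphi\in\mathcal H$ and scalar $\chi\in\mathcal H$, define
$$a(U,\varphi)=\int_\Omega\mathbb S(DU):D\varphi,\qquad \Psi(\chi)=\int_\Omega\psi\chi-\int_\Sigma\pi\chi,$$
$$\mathcal B[q,h](\varphi)=\int_\Omega\Big\{-q\Big(\operatorname{Div}\varphi-\frac g{c^2}\varphi_z\Big)+\bar\rho\mathcal N^2h\varphi_z\Big\}+g\bar\rho(1)\int_\Sigma h\varphi_z .$$
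Insert $s=\partial h+\pi/K+\mathfrak n$ into $\psi$, integrate by parts and use (1.2). This gives
$$\Psi(\chi)=\mathcal B[q,h](\chi\mathbf e)+g\int_\Omega\bar\rho\,\mathfrak n\chi .\tag{2.6}$$
The weak form of (2.4) is therefore
$$\int_\Omega\bar\rho U_t\cdot\varphi+a(U,\varphi)+\mathcal B[q,h](\varphi)=\mathfrak F(\varphi),\tag{2.7}$$
where
$$\mathfrak F(\varphi)=\Psi(\nabla h\cdot\varphi')-\int_\Omega\Big\{F_1:D\varphi+\bar\rho\big(sU_t+(1+s)u\cdot\nabla U\big)\cdot\varphi+(\partial h\nabla q+g\bar\rho r\nabla h)\cdot\varphi'+g\bar\rho\,\mathfrak n\varphi_z\Big\}.$$

### 2.3. The linear system

The linear problem has unknowns $U$ and $\Xi=(\xi,h)$, both vanishing on $\Sigma_b$:
$$
\begin{cases}
\bar\rho U_t-\operatorname{Div}\mathbb S(DU)+(\nabla q,\psi)=f,\qquad (\mathbb S(DU)\mathbf e-\pi\mathbf e)|_\Sigma=\mathfrak b,\qquad \Xi_t=U+G,\\
s:=-\nabla\cdot\xi,\quad \pi:=-K\operatorname{Div}\Xi,\quad q:=\pi+g\bar\rho h,\quad \psi:=\partial\pi+g\bar\rho s .
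\end{cases}\tag{2.8}
$$
Its restoring force is the symmetric form $b(\Xi,\varphi)=\mathcal B[q,h](\varphi)$, and
$$b(\Xi,\Xi)=\int_\Omega\Big(\frac{q^2}K+\bar\rho\mathcal N^2h^2\Big)+g\bar\rho(1)\int_\Sigma h^2 .\tag{2.9}$$

Given a solution of (1.3) satisfying (1.5), define
$$\xi=\xi_0+\int_0^t(1+s)u\,d\tau,\qquad \mathfrak h=\int_0^y\mathfrak n\,dy',\qquad \Xi=(\xi,h+\mathfrak h).$$
By (2.2) and (2.3), we have exactly $-\nabla\cdot\xi=s$ and $-K\operatorname{Div}\Xi=\pi$. So $(U,\Xi)$ solves (2.8) with the same $s,\pi,\psi,\mathfrak b$, with $(h,q)$ replaced by $(h+\mathfrak h,\,q+g\bar\rho\mathfrak h)$, and with
$$f=\operatorname{Div}F_1+F_0+(g\bar\rho\nabla\mathfrak h,0),\qquad G=(su,\ \mathfrak h_t-u\cdot\nabla h).\tag{2.10}$$

## 3. Preliminary estimates

Korn's inequality gives $a(\varphi,\varphi)\sim\|\varphi\|_{H^1}^2$ on $\mathcal H$. When $n=2$ and $\mu'=0$, one applies its trace-free version [4] on unit cubes; a conformal Killing field that vanishes on a face is zero.

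We use $a$ as the inner product of $\mathcal H$, and set $\|F\|_{N,*}=\|\Lambda^NF\|_{\mathcal H'}$. At a fixed frequency $k$, the corresponding space $\mathcal H_k$ has norm equivalent to $\|\partial\varphi\|+\langle k\rangle\|\varphi\|$. Hence
$$\langle k\rangle\|\varphi\|+\langle k\rangle^{1/2}\|\varphi\|_{L^\infty}\lesssim\|\varphi\|_{\mathcal H_k}.\tag{3.1}$$

**Lemma 3.1.** (i) *If multiplication maps $B_1\times B_2$ into $B_3$ and $m\ge0$, then $\|f_1f_2\|_{m,B_3}\lesssim|f_1|_{m,B_1}\|f_2\|_{m,B_2}$. Also $|f|_{m,B}\lesssim\|f\|_{m+2,B}$ and $\|f\|^2_{m,L^\infty}\lesssim\|f\|_m\|f\|_{m,H^1}$.*

(ii) *For real $m\ge2$ and $j=0,1$,*
$$\|f_1f_2\|_m\lesssim\|f_1\|_\infty\|f_2\|_m+\|f_1\|_m\|f_2\|_\infty,$$
$$\|f_1f_2\|_{H^{j,m}}\lesssim\|f_1\|_{H^{1,2}}\|f_2\|_{H^{j,m}}+\|f_1\|_{H^{1,m}}\|f_2\|_{H^{j,2}} .$$
*If $\|\zeta\|_{H^{1,2}}$ is small, then $O(\zeta)$ is bounded by a multiple of $\zeta$ in each of $\|\cdot\|_m$, $\|\cdot\|_{m,H^1}$ and $H^{1,m}$.*

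(iii) *If $\mathcal Tf+\beta(y)f=F$ with $\beta\ge\beta_0\ge0$, and $m\ge3$, then*
$$\frac d{dt}\|f\|_m+\beta_0\|f\|_m\le\|F\|_m+C\|\nabla u\|_\infty\|f\|_m+C\|u\|_{m,L^\infty}\|f\|_3 .$$
*For $m=2$, the last two terms are replaced by $C\|u\|_{3,L^\infty}\|f\|_2$. An additional term $f\nabla\cdot u$ in the equation only changes $\|u\|_{m,L^\infty}$ into $\|u\|_{m+1,L^\infty}$.*

*Proof.* Part (i) follows from the inequalities of Young, Cauchy–Schwarz and Agmon. For (ii) and (iii), apply the Moser and Kato–Ponce estimates on $\mathbb R^n$ for each $y$, and use $\sup_y\|f\|_{H^m(\mathbb R^n)}\le C\|f\|_{m,L^\infty}\lesssim\|f\|_{m,H^1}$. ∎

**Lemma 3.2.** *We have $\|f\|_{N,*}\lesssim\|f\|_{N-1}$ and*
$$\|f_1f_2\|_{N,*}\lesssim\|f_1\|_{N-1}|f_2|_{0,L^\infty}+|f_1|_0\|f_2\|_{N-\frac12}.\tag{3.2}$$
*If $\Phi(\chi)=\int_\Omega\phi\chi+\int_\Sigma\phi_\Sigma\chi$, then the functional $(f\Phi)(\chi)=\Phi(f\chi)$ satisfies*
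$$\|f\Phi\|_{N,*}\lesssim|f|_{1,H^1}\|\Phi\|_{N,*}+\|f\|_{N-\frac12}|\phi|_0+\|f\|_{H^{N-\frac12}(\Sigma)}\|\hat\phi_\Sigma\|_{L^1}.\tag{3.3}$$

*Proof.* The first bound follows from (3.1). For the products, split the convolution according to which factor has the larger frequency, and put the power of $\langle k\rangle$ on that factor. Then (3.1) gives (3.2), and also the part of (3.3) in which $f$ has the larger frequency. For the remaining part of (3.3), use $\|\hat f(l)\chi\|_{\mathcal H_{k-l}}\lesssim\langle l\rangle\|\hat f(l)\|_{H^1}\|\chi\|_{\mathcal H_k}$. ∎

The next lemma recovers the pressure at an adjustable vertical scale.

**Lemma 3.3.** *Let $k\ne0$, let $L\ge1$ be an integer, and let $q\in L^2(0,1)$, $h\in H^1(0,1)$. There is $\varphi\in H^1_0(0,1)$, with $\varphi'$ parallel to $k$, such that*
$$|k|\|\varphi'\|+\frac{|k|}L\|\partial\varphi'\|+L\|\varphi_z\|+\|\partial\varphi_z\|\lesssim\|q\|,$$
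$$\|q\|^2\le|\mathcal B[q,h](\varphi)|+\frac CL(\|q\|+\|h\|)\|q\| .$$

*Proof.* Divide $(0,1)$ into $L$ equal intervals. On each of them, let $\tilde q$ be a rescaled bump function with the same integral as $q$. Then $\tilde q\in H^1_0$ and $\|\tilde q\|+L^{-1}\|\partial\tilde q\|\lesssim\|q\|$. Take $\varphi'=-ik|k|^{-2}\tilde q$ and $\varphi_z=\int_0^y(q-\tilde q)$. Since $\varphi_z$ vanishes at all division points, $\|\varphi_z\|\lesssim\|q\|/L$. Finally $\operatorname{Div}\varphi=q$, and the last inequality follows from the definition of $\mathcal B$. ∎

For $|I|\le3$, let $\|\mathfrak b\|_{\mathbb B^m(I)}$ be the norm of $\mathbf 1_I\mathfrak b$ in $H^{1/4}(\mathbb R;H^m(\Sigma))\cap L^2(\mathbb R;H^{m+1/2}(\Sigma))$. Let $\mathbb M^m=C^{1/2}(I;H^m(\Sigma))\cap L^\infty(I;H^{m+1/2}(\Sigma))$.

**Lemma 3.4.** *Let $m\ge2$, and let $I$ start at $t_0$. The problem*
$$\bar\rho U_t-\operatorname{Div}\mathbb S(DU)=f,\qquad \mathbb S(DU)\mathbf e|_\Sigma=\mathfrak b,\qquad U|_{\Sigma_b}=0,$$
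*with $U(t_0)\in\Lambda^{-m}\mathcal H$, has a unique solution, and*
$$\|U\|_{\mathbb E^m}\lesssim\|U(t_0)\|_{H^{1,m}}+\|f\|_{L^2H^{0,m}}+\|\mathfrak b\|_{\mathbb B^m}.$$
*For any $U$ vanishing on $\Sigma_b$ and any $\chi$, $\mathfrak b$,*
$$\|DU\|_{\mathbb B^m}\lesssim\|U\|_{\mathbb E^m},\qquad |I|^{-1/4}\|\chi\|_{\mathbb B^m}\lesssim\|\chi\|_{\mathbb M^m}\lesssim\|\chi\|_{\mathbb K^m},$$
$$\|\chi\mathfrak b\|_{\mathbb B^m}\lesssim\|\chi\|_{\mathbb M^2}\|\mathfrak b\|_{\mathbb B^m}+\|\chi\|_{\mathbb M^m}\|\mathfrak b\|_{\mathbb B^2}.$$
*All constants are independent of $I$.*

*Proof.* For zero initial data, extend $f$ and $\mathfrak b$ by zero and transform in $(t,x)$. Let $\omega^2=|\lambda|+\langle k\rangle^2$, where $\lambda$ is the Laplace variable and $\operatorname{Re}\lambda\ge0$. Testing with $U$ gives
$$\omega^2\|U\|+\omega\|\partial U\|\lesssim\|f\|+\omega^{1/2}|\mathfrak b|.$$
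The equation then bounds $\|\partial^2U\|$, and we conclude by Plancherel's theorem. Initial data are handled by the self-adjoint semigroup associated with $a$.

The same semigroup extends any $U\in\mathbb E^m(I)$ beyond both ends of $I$. The bound for $DU$ then follows from the parabolic trace theorem, because the functions $\mathbf 1_I$ are uniformly bounded multipliers on $H^{1/4}(\mathbb R)$. The other bounds follow from $\|\mathbf 1_I\|_{H^{1/4}}\lesssim|I|^{1/4}$, from $\|\chi\|^2_{H^m(\Sigma)}\lesssim\|\chi\|_m\|\chi\|_{m,H^1}$, and from the description of $H^{1/4}$ by differences. ∎

When $Z_2(I)$ is small, Lemmas 3.1 and 3.4 give, for the terms in (2.4),
$$\|\operatorname{Div}F_1+F_0\|_{L^2(I;H^{0,m})}+\|\mathfrak b\|_{\mathbb B^m(I)}\lesssim Z_2(I)Z_m(I).\tag{3.4}$$

*Proof of Theorem 1.1.* Let $I=[0,\tau]$. Consider the fields $U$ with $U(0)=U_0$, $U|_{\Sigma_b}=0$ and $\|U\|_{\mathbb E^m}\le AE_m(0)$ for $3\le m\le N$. They form a closed subset of $\mathbb E^2$.

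For such a $U$, solve the two linear transport equations in (1.3), first for $h$ and then for $\log(\rho/\bar\rho)$. Differentiate the first twice and the second once. Lemma 3.1 gives $\|\zeta\|_{\mathbb K^m}\lesssim AE_m(0)$ if $A\varepsilon_0$ is small.

Now define $\tilde U$ by Lemma 3.4, evaluating $\nabla q,\psi,\pi|_\Sigma,F_0,F_1,\mathfrak b$ in (2.4) at $(U,\zeta)$. The linear terms contribute at most $C\tau^{1/4}\|\zeta\|_{\mathbb K^m}$. With (3.4), we get
$$\|\tilde U\|_{\mathbb E^m}\le CE_m(0)+C(\tau^{1/4}+A\varepsilon_0)AE_m(0).$$

For two fields $U_1,U_2$, the differences of the transport equations contain the term $(u_1-u_2)\cdot\nabla\zeta_2$. The bounds of order 3 control it in $H^{1,2}$. So the same estimates with $m=2$ give $\|\zeta_1-\zeta_2\|_{\mathbb K^2}\lesssim\|U_1-U_2\|_{\mathbb E^2}$ and
$$\|\tilde U_1-\tilde U_2\|_{\mathbb E^2}\le C(\tau^{1/4}+A\varepsilon_0)\|U_1-U_2\|_{\mathbb E^2}.$$
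Take $A=2C$, and then $\tau$ and $\varepsilon_0$ small. The map is a contraction, and the difference estimate gives uniqueness. After decreasing $\varepsilon_0$, finitely many steps reach $t=2$. ∎

## 4. Energy estimates of the tangential derivatives

In Sections 4–7 we assume $\min\mathcal N^2>0$. In this section and in Section 6, $N$ is large, the data are as in Theorem 1.2, and the solution exists on $[0,t_*]$ with $t_*\ge1$. We assume
$$\mathcal P_6(t)\le\delta\quad(1\le t\le t_*),\qquad \varepsilon\le\delta\ll1 .\tag{4.1}$$
The quantity $\mathcal P_6$ is finite and continuous, because (2.2) propagates $\partial^2s\in H^{0,N-1}$.

By (4.1), $E_3\lesssim\delta$. Hence $Z_3(I)\lesssim\delta$ on unit intervals. For $m\ge6$, Lemma 3.1 gives on $I_t$
$$T^{\frac38}\|O(\zeta)\|_{m-1}+T^{\frac14}\|O(\zeta)\|_{m-1,L^\infty}+T^{\frac18}\|O(\zeta)\|_{m-1,H^1}\lesssim\mathcal P_m(t).\tag{4.2}$$
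The quantities that are controlled only in time average are collected in
$$\gamma(t)=\delta+T\|U\|_{6,W^{1,\infty}}+T^{7/8}\|(U_t,\psi)\|_6,\qquad \|\gamma\|_{L^2(I_t)}\lesssim\delta .$$
Define
$$X=\|(U,q,h)\|_N+\|h\|_{H^N(\Sigma)},\qquad Y=\|Dh\|_N+\|\partial s\|_{N-1},$$
$$V=\|DU\|_N,\qquad B=\|\mathcal B[q,h]\|_{N,*},$$
$$W_0=T^{-1/2}X+T^{-1}Y,\qquad W=V+B+W_0+\delta,\qquad R=\delta W+\gamma W_0 .$$
We will bound every nonlinear error by $R$. In $R$, the factor $\gamma$, which is not pointwise small, multiplies only $W_0$.

### 4.1. Dual estimates of the pressure and the thickness

Let $\|f\|_\sharp=\|f\|_N+T^{1/4}\|f\|_{N-1/2}$.

**Lemma 4.1.** *We have*
$$\|r\|_N\lesssim T^{1/2}W_0,\qquad \|O(\zeta)\|_\sharp\lesssim TW_0,\qquad \|O(\zeta)DU\|_\sharp\lesssim R,\tag{4.3}$$
$$|\langle q,f\rangle_N|\lesssim W\|f\|_\sharp\ \text{ for all }f,\qquad \|q\|_N\lesssim T^{1/4}W .\tag{4.4}$$

*Proof.* Clearly $\|\pi\|_N\lesssim T^{1/2}W_0$ and $\|\zeta\|_N\lesssim TW_0$. Therefore
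$$\|r\|_N\lesssim\|\pi\|_N+\|\pi\|_\infty\|\zeta\|_N\lesssim T^{1/2}W_0 .$$
Interpolation gives $\|\nabla h\|^2_{N-1/2}\lesssim XY$. Integrating by parts in $y$,
$$\|\partial h\|^2_{N-\frac12}=\langle\partial h,s-r\rangle_{N-\frac12}\lesssim X\|s\|_{N-1,H^1}+Y\|r\|_N\lesssim T^{3/2}W_0^2 .$$
This proves the second bound in (4.3). The third follows from (4.2) and
$$\|O(\zeta)DU\|_\sharp\lesssim T^{1/4}\|\zeta\|_\infty V+\|DU\|_\infty\|\zeta\|_\sharp .$$

For $|k|\ge1$, let $\omega=1+T^{1/4}|k|^{-1/2}$ and apply Lemma 3.3 with $L=\lceil|k|\omega\rceil$. Then $\|\varphi\|_{\mathcal H_k}\lesssim\omega\|\hat q\|$ and $L\omega\ge T^{1/2}$. Hence
$$\omega^{-1}\|\hat q\|\lesssim\|\mathcal B[\hat q,\hat h]\|_{\mathcal H_k'}+T^{-1/2}(\|\hat q\|+\|\hat h\|).$$
The frequencies $|k|\le1$ are bounded by $\|q\|_0\lesssim\delta\le W$. The Cauchy–Schwarz inequality now gives the first bound in (4.4). Taking $f=q$ gives the second. ∎

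### 4.2. Estimate of the nonlinear force

**Lemma 4.2.** *We have $\|\mathfrak F\|_{N,*}\lesssim R$.*

*Proof.* By (4.3), $\|F_1\|_N\lesssim R$. By (4.1), (4.3) and Lemma 3.1(ii),
$$\|(1+s)u\cdot\nabla U\|_{N-1}\lesssim\delta V+\delta^2T^{-2}\|s\|_N\lesssim\delta W,$$
$$\|r\nabla h\|_{N-1}\lesssim\delta T^{-1/2}(X+\|r\|_N)\lesssim\delta W .$$
By (3.2), (4.1), (4.2) and Lemma 4.1,
$$\|\partial h\nabla q\|_{N,*}+\|q\,\partial h\|_{N,*}\lesssim\|q\|_N\,\delta T^{-1/4}+\delta T^{-3/4}\|\partial h\|_{N-\frac12}\lesssim\delta W .$$
For the remaining terms of (2.3),
$$\|h^2\|_N+\|h^2\|_{H^N(\Sigma)}+\|O(1)\pi^2\|_N\lesssim\delta T^{-1/2}X+\delta^2T^{-1}\|\zeta\|_N\lesssim\delta W .$$
Integrating $\partial\mathfrak n_1$ by parts, we get $\|\mathfrak n\|_{N,*}\lesssim\delta W$. By (2.6), this also gives $\|\Psi\|_{N,*}\lesssim W$.

By (2.5), the Fourier transform of $\pi|_\Sigma$ has $L^1$ norm at most $C\gamma/T$. The trace theorem gives $\|\nabla h\|_{H^{N-1/2}(\Sigma)}\lesssim Y$. So (3.3) yields
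$$\|\nabla h\,\Psi\|_{N,*}\lesssim\delta W+T^{3/4}W_0\,\gamma T^{-7/8}+Y\gamma T^{-1}\lesssim R,$$
$$\|sU_t\|_{N,*}\lesssim\delta\|U_t\|_{N,*}+T^{3/4}W_0\,\gamma T^{-7/8}.$$
Finally, $\|U_t\|_{N,*}\lesssim V+B+\|\mathfrak F\|_{N,*}$ by (2.7). Summing all the bounds and absorbing $\delta\|\mathfrak F\|_{N,*}$ proves the lemma. ∎

### 4.3. The top-order energy

**Proposition 4.1.** *We have $X^2+T^{-1}Y^2+\int_0^tV^2\,d\tau\lesssim\delta^2T^2$.*

*Proof.* Let
$$\mathcal E_1=\|\sqrt{\bar\rho}\,U\|_N^2+\|q/\sqrt K\|_N^2+\|\sqrt{\bar\rho}\,\mathcal Nh\|^2_N+g\bar\rho(1)\|h\|^2_{H^N(\Sigma)}\sim X^2 .$$
Apply $\Lambda^N$ to (2.7) and test with $\Lambda^NU$. Use the equation for $q$ in (2.1), and $\mathcal Th=w$ both in $\Omega$ and on $\Sigma$. The linear terms involving $\mathcal B$ cancel.

The transport terms are bounded by $C\|\nabla u\|_\infty X^2+C\|\nabla(q,h)\|_\infty VX\lesssim WR$. By Lemma 4.1, the term $\langle q,O(\zeta)DU\rangle_N$ is also bounded by $CWR$. With Lemma 4.2, we obtain, for some $c_0>0$,
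$$\mathcal E_1'+c_0V^2\lesssim WR .\tag{4.5}$$

To recover $B$, let $\mathcal E_2$ be the $\mathcal H'$ inner product of $\bar\rho\Lambda^NU$ and $\Lambda^N\mathcal B[q,h]$. Then $|\mathcal E_2|\lesssim X^2$. When the time derivative falls on $U$, equation (2.7) gives at most $-B^2+CB(V+R)$. When it falls on $\mathcal B$, move one factor $\Lambda$ onto $U$ and use $\|U\|_{N+1,*}\lesssim V$. By (2.1) and (4.3), this contribution is at most
$$CV\big(\|(q_t,h_t)\|_{N-1}+\|h_t\|_{H^{N-1}(\Sigma)}\big)\lesssim V(V+R).$$
Thus
$$\mathcal E_2'+\tfrac12B^2\lesssim V^2+WR .\tag{4.6}$$

Next apply Lemma 3.1(iii) to $Dh$ at order $N$, and at order $N-1$ to
$$\mathcal T\partial s+\partial s\,\nabla\cdot u=-\nabla\cdot((1+s)\partial u).$$
Since $\|u\|_{N,L^\infty}\lesssim V$, this gives $Y'\lesssim V+\gamma W_0$. Consequently
$$(Y^2/T)'=2YY'/T-Y^2/T^2\le C(V^2+\gamma^2W_0^2).\tag{4.7}$$

For a small constant $\beta>0$, the functional $\mathcal E=\mathcal E_1+\beta\mathcal E_2+\beta Y^2/T$ is equivalent to $TW_0^2$. Combine (4.5)–(4.7), and use Young's inequality together with $\delta\le\gamma$. For small $\delta$ we get
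$$\mathcal E'+c_1(V^2+B^2)\le C(\gamma+\gamma^2)\,\mathcal E/T+C\gamma\delta^2 .$$
We have $\int_0^t(\gamma+\gamma^2)(1+\tau)^{-1}d\tau\lesssim\delta(1+\log T)$. Gronwall's inequality therefore gives $\mathcal E+\int_0^tV^2\lesssim\delta^2T^{1+C\delta}$. ∎

### 4.4. Estimates of the normal derivatives

**Proposition 4.2.** *We have $Z_{N-1}(I_t)\lesssim\delta T^{3/2}$ and $\mathcal P_{N-4}(t)\lesssim\delta T^5$.*

*Proof.* Let $M(t)=\sup_{\tau\le t}\|\zeta\|_{H^{1,N-1}}$, and let $I=[\tau,\tau+1]\subset[0,t]$. If $\tau\ge1$, Proposition 4.1 provides $t_0\in[\tau-1,\tau]$ with $V(t_0)\lesssim\delta T$. If $\tau<1$, take $t_0=0$. Theorem 1.1, applied from $t_0$, gives
$$Z_{N-1}(I)\lesssim\delta T+M(t).\tag{4.8}$$
Since $\partial h$ is a function of $(y,s,\pi)$, we have $\|\zeta\|_{H^{1,N-1}}\lesssim X+Y+\|\partial\pi\|_{N-1}$.

For $\partial\pi$ we use the damping mechanism of Matsumura and Nishida [19]. Let $\nu=\frac43\mu+\mu'$ and $\Theta=\nu\,\partial(\pi/K)+\bar\rho w$. The pressure equation gives
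$$\mathcal T\partial(\pi/K)=-\partial^2w-\partial\nabla\cdot u+\partial(O(\zeta)DU)-K^{-1}\partial u\cdot\nabla\pi .$$
Eliminating $\partial^2w$ with the vertical component of (2.4), we find
$$\mathcal T\Theta+(K/\nu)\Theta=F.$$
Here $F$ is a combination, with smooth coefficients depending on $y$, of the linear terms $\nabla DU,s,\pi,w$ and the nonlinear terms
$$\operatorname{Div}F_1+F_0,\qquad \partial(O(\zeta)DU),\qquad \partial u\cdot\nabla\pi,\qquad u\cdot\nabla w .$$
By Proposition 4.1, Lemma 3.1(ii) and (3.4),
$$\|F\|_{L^2(I;H^{0,N-1})}\lesssim\delta T^{3/2}+\delta Z_{N-1}(I).$$
Since $\|\nabla u\|_\infty+\|\Theta\|_3\lesssim\delta$, Lemma 3.1(iii) and (4.8) give $M(t)\lesssim\delta T^{3/2}+\delta M(t)$. This proves the first claim.

Finally,
$$\mathcal T\partial^2s+\partial^2s\,\nabla\cdot u=-\nabla\cdot\big(2\partial s\,\partial u+(1+s)\partial^2u\big).$$
The right side is bounded by $C\delta T^{3/2}$ in $L^2(I;H^{0,N-2})$. By (4.1), $\|\partial^2s\|_3\lesssim\delta T^{1/8}$ and $\|\nabla u\|_\infty$ is integrable in time. Lemma 3.1(iii) thus yields $\|\partial^2s\|_{N-2}\lesssim\delta T^{5/2}$. Together with Lemma 3.1(i), these bounds prove the second claim. ∎

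## 5. Decay estimates for the linearized system

### 5.1. Resolvent estimates

Fix $k\neq0$, let $\kappa=|k|$, and consider (2.8) with $f=\mathfrak b=G=0$. We write $A\prec A'$ if $A\le C\langle k\rangle^{k_0}A'$ with an absolute exponent $k_0$.

If $n=2$, the component of $u$ orthogonal to $k$ solves a decoupled heat equation and decays exponentially, with all its derivatives, for $t\ge1$. The corresponding component of $\xi$ does not enter (1.4). We may therefore assume that $u$ and $\xi$ are parallel to $k$, so that $|s|=\kappa|\xi|$.

The seminorm adapted to the boundary layer is
$$[\xi]=\sup\Big\{\Big|\int_0^1\partial\xi\cdot\partial\bar\varphi\Big|:\ \varphi\in H^1,\ \|\varphi\|\|\varphi\|_{H^1}\le1\Big\}.$$
The integral is bounded both by $\|\partial\xi\|\|\partial\varphi\|$ and by $2\|\partial\xi\|_{L^\infty}\|\varphi\|_{L^\infty}+\|\partial^2\xi\|\|\varphi\|$. Agmon's inequality then gives
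$$[\xi]\lesssim\|\xi\|_{H^1}^{1/2}\|\xi\|_{H^2}^{1/2}.\tag{5.1}$$
Put
$$d_0=\|U_0\|+\|\xi_0\|_{H^1}+\|h_0\|_{H^2},\qquad d=d_0+[\xi_0].$$

Let $\mathfrak m(\Xi,\varphi)=\int\bar\rho\,\Xi\cdot\bar\varphi$. In this subsection, $\Xi,s,\pi,q$ and $U=\lambda\Xi-\Xi_0$ denote Laplace transforms in time. They satisfy
$$Q_\lambda(\Xi,\varphi):=(\lambda^2\mathfrak m+\lambda a+b)(\Xi,\varphi)=\mathfrak m(U_0+\lambda\Xi_0,\varphi)+a(\Xi_0,\varphi)=:\mathcal L(\varphi).\tag{5.2}$$

**Lemma 5.1.** *There is $\theta_0>0$, independent of $k$, such that (5.2) has a unique solution, holomorphic in $\lambda$, for $\lambda\ne0$ with $|\arg\lambda|\le\frac\pi2+\theta_0$. For $|\lambda|\le1$, set $\ell=1+(\kappa^2/|\lambda|)^{1/4}$. Then, for $j=0,1$,*
$$\|\Xi\|_{H^j}\prec d|\lambda|^{-1}\ell^{j-\frac32},\qquad \|(h,\pi)\|_{H^j}\prec d|\lambda|^{-\frac12}\ell^{j-\frac12},\qquad \|q\|\prec d|\lambda|^{-\frac12}\ell^{-\frac32},$$
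$$\|U\|_{H^2}\prec d\,\ell^{\frac12},\qquad \|\Xi\|_{L^\infty}\prec d_0|\lambda|^{-1}\ell^{-\frac12}.$$
*For $|\lambda|\ge1$, all these norms are $\prec|\lambda|^3d_0$.*

*Proof.* **Step 1: coercivity.** On the diagonal, $0\le\mathfrak m,b\lesssim a$. So the smaller of $|\lambda|\mathfrak m$ and $b/|\lambda|$ is at most $Ca$, and
$$|\lambda|\mathfrak m+b/|\lambda|\le\big||\lambda|\mathfrak m-b/|\lambda|\big|+Ca .$$
With $\theta=\arg\lambda$, we have
$$Q_\lambda/\lambda=a+\cos\theta\,(|\lambda|\mathfrak m+b/|\lambda|)+i\sin\theta\,(|\lambda|\mathfrak m-b/|\lambda|).$$
For small $\theta_0$ it follows that $|Q_\lambda|\gtrsim|\lambda|a+b$, and the Lax–Milgram theorem applies. Put
$$\mathsf x^2=b(\Xi,\Xi)\sim\|q\|^2+\|h\|^2+|h(1)|^2,\qquad \mathsf y^2=\|\Xi\|_{H^1}^2+\mathsf x^2/|\lambda| .$$
Then $|\lambda|\mathsf y^2\lesssim|\mathcal L(\Xi)|$.

**Step 2: the boundary layer scale.** Let $|\lambda|\le1$. Since $s=\partial h+\pi/K$, an integration by parts gives $\|s\|^2\lesssim\mathsf x\|s\|_{H^1}$. Thus
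$$\|\xi\|^2\lesssim\mathsf x\mathsf y/\kappa\le|\lambda|^{1/2}\mathsf y^2/\kappa .$$
Also $\|\xi\|\le\mathsf y$ and $\|h\|\lesssim|\lambda|^{1/2}\mathsf y$. Altogether, $\|\Xi\|\prec\mathsf y/\ell$.

In $a(\Xi_0,\varphi)$, the product $\partial\xi_0\cdot\partial\bar\varphi'$ is controlled by $[\xi_0]$. Every other term containing $\partial\varphi$ can be integrated by parts. Therefore
$$|\mathcal L(\varphi)|\prec d\,\|\varphi\|^{1/2}\|\varphi\|_{H^1}^{1/2},\qquad |\mathcal L(\varphi)|\prec d_0\|\varphi\|_{H^1}.\tag{5.3}$$
Step 1 now gives
$$\mathsf y\prec d|\lambda|^{-1}\ell^{-1/2},\qquad \mathsf y\prec d_0|\lambda|^{-1},\qquad \mathsf x\prec d|\lambda|^{-1/2}\ell^{-1/2}.$$
This proves the bounds for $\Xi$ and for $\|(h,\pi)\|$. Since $\kappa\le|\lambda|^{1/2}\ell^2$, it also gives $\|s\|+\|\partial h\|\prec d|\lambda|^{-1/2}\ell^{1/2}$.

**Step 3: the pressure.** Take $\varphi$ from Lemma 3.3 with $L=\lceil\ell\rceil$. Then $\|\varphi\|\prec\|q\|/\kappa$ and $\|\varphi\|_{H^1}\prec\ell\|q\|/\kappa$. By (5.2), (5.3) and Step 2, $|b(\Xi,\varphi)|\prec d\ell^{1/2}\|q\|/\kappa$. Hence
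$$\|q\|\prec d\ell^{1/2}/\kappa+\mathsf x/\ell .$$
If $\kappa^2\ge|\lambda|$, then $\kappa\sim|\lambda|^{1/2}\ell^2$, and this is the claimed bound. Otherwise $\ell\le2$, and $\|q\|\lesssim\mathsf x$ suffices.

**Step 4: second derivatives.** We know that $\|U\|_{H^1}\prec d$. The horizontal momentum equation gives $\|\partial^2u\|\prec\kappa\|q\|+d\prec d\ell^{1/2}$. The vertical equation and the identity $\lambda\pi=-K\operatorname{Div}(U+\Xi_0)$ give
$$\|\nu\partial^2w-\partial\pi-g\bar\rho s\|+\|\lambda\partial\pi+K\partial^2w\|\prec d .$$
In the sector, $|1+\nu\lambda/K|\gtrsim1$. So $\|\partial\pi\|\prec\|s\|+d$, and then $\|\partial^2w\|\prec|\lambda|\|\partial\pi\|+d\prec d$.

For $|\lambda|\ge1$, Step 1 gives $\|\Xi\|_{H^1}\prec d_0$. The equations used in Step 4 then give the polynomial bounds. ∎

### 5.2. Decay in time

For $t\ge1$, invert the Laplace transform along the arc $|\lambda|=1/t$ and the two rays $\arg\lambda=\pm(\frac\pi2+\theta_0)$, $|\lambda|\ge1/t$. Let $\ell_t=1+(\kappa^2t)^{1/4}$. On this contour, $(t|\lambda|)^{-1/4}\le\ell/\ell_t\le1$.

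So a bound $|\lambda|^{\alpha-1}\ell^{\beta}$ becomes $t^{-\alpha}\ell_t^{\beta}$, and the part $|\lambda|\ge1$ is exponentially small in $t$. Polynomials in $\lambda$ integrate to zero, so $U$ and $U_t$ may also be computed from $\lambda\Xi$ and $\lambda^2\Xi$. We obtain
$$
\begin{gathered}
\|U\|_{H^j}\prec d\,t^{-1}\ell_t^{j-\frac32}\ \ (j\le2),\qquad \|U_t\|\prec d\,t^{-2},\qquad \|U\|_{L^\infty}\prec d_0t^{-1}\ell_t^{-\frac12},\\
\|s\|_{H^j}\prec d\,\kappa\,\ell_t^{j-\frac32},\qquad \|(h,\pi)\|_{H^j}\prec d\,t^{-\frac12}\ell_t^{j-\frac12}\ \ (j\le1),\qquad \|q\|\prec d\,t^{-\frac12}\ell_t^{-\frac32}.
\end{gathered}\tag{5.4}
$$
In Agmon's inequality the powers of $\ell_t$ cancel:
$$\|U\|_{W^{1,\infty}}\prec d\,t^{-1},\qquad\|(h,\pi)\|_{L^\infty}\prec d\,t^{-1/2}.\tag{5.5}$$

Let $\mathcal P^\circ_m$ denote (1.4) without the term containing $\|s\|_{m,H^2}$.

**Proposition 5.1.** *There is an absolute integer $m\ge9$ with the following property. Let $(U,\Xi)$ solve (2.8), with $G|_{\Sigma_b}=0$ and $\|U_0\|_{m,H^1}+\|\Xi_0\|_{m,H^2}\le A$. Suppose that, for every integer $j\ge0$ and $I=[j,j+1]$,*
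$$\big\|\,\|f\|_m+\|G'\|_{m,H^1}+\|G_z\|_{m,H^2}\big\|_{L^2(I)}+\|\mathfrak b\|_{\mathbb B^m(I)}\le A\langle j\rangle^{-13/12},\tag{5.6}$$
$$\big\|\,\|G'\|_{m,[\cdot]}\big\|_{L^2(I)}\le A\langle j\rangle^{-25/24}.\tag{5.7}$$
*Then $\mathcal P_7^\circ(t)\lesssim A$ for all $t\ge1$.*

*Proof.* We have $\ell_t\prec t^{1/4}$, and $\kappa\ell_t^{-\beta}\prec t^{-\beta/4}$ for $0\le\beta\le2$. For $n=1,2$,
$$\|\langle k\rangle^{-2}\ell_t^{-1/2}\|_{L^2_k}\lesssim t^{-1/8},\qquad \|\langle k\rangle^{-2}\ell_t^{-3/2}\|_{L^2_k}\lesssim t^{-1/4}.$$
Consider first the homogeneous problem, and estimate $\psi$ from the momentum equation. By (5.4) and (5.5), each norm that carries a weight $T^\alpha$ with $\alpha\le1$ in $\mathcal P_7^\circ$ is at most $Ct^{-\alpha}\|\langle k\rangle^{m'}d\|_{L^2_k}$. Here $m'\ge9$ is an absolute integer. Moreover,
$$|U|_{7,L^\infty}\lesssim t^{-9/8}\|\langle k\rangle^{m'}d_0\|_{L^2_k}.$$

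Take $m=m'+2$. On an interval of length 3, the forced problem is solved by iterating Lemma 3.4, as in the proof of Theorem 1.1. This works because $s,h,\pi$ are time integrals of $U+G$ and its first derivatives. The initial norms and the norms in (5.6) then control $U$ in $\mathbb E^{m'}$, $h$ in $L^\infty H^{2,m'}$, and $\xi,s,\pi$ in $L^\infty H^{1,m'}$. In particular they control $d_0$. Since $\xi_t=u+G'$, adding the norm in (5.7) also controls $d$.

Now split the forcing into its restrictions to the intervals $[j,j+1]$. For the $j$-th piece, use the local estimate on $[j,j+3]$. For later times, use the homogeneous estimate starting at time $j+1$. Treat the initial data in the same way. The conclusion follows from
$$\sum_{j\le t}\langle t-j\rangle^{-\alpha}\langle j\rangle^{-\frac{25}{24}}\lesssim T^{-\alpha}\quad(0\le\alpha\le1),\qquad \sum_{j\le t}\langle t-j\rangle^{-\frac98}\langle j\rangle^{-\frac{13}{12}}\lesssim T^{-\frac{13}{12}}.\qquad∎$$

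## 6. Estimates of the nonlinear terms

Let $m$ be as in Proposition 5.1, and fix $N=10+240m$. Interpolating between (4.1) and Proposition 4.2 gives
$$\mathcal P_{m+6}(t)\lesssim\delta_*:=\delta T^{1/48}.\tag{6.1}$$
By (4.2), $\|O(\zeta)\|_{m+5,H^1}\lesssim1$. Factors $O(1)$ are therefore harmless in all the products below.

**Lemma 6.1.** *The terms (2.10) and $\mathfrak b$, extended by zero after $t_*$, satisfy (5.6) and (5.7) with $A\lesssim\delta^2$. Moreover,*
$$\|\mathfrak h\|_{m+1}\lesssim\delta^2T^{-\frac{13}{12}},\qquad \|\mathfrak h\|_{m,H^1}\lesssim\delta^2T^{-\frac56},\qquad \big\|\,\|su\|_{m,H^2}\big\|_{L^2(I_t)}\lesssim\delta^2T^{-\frac{11}{12}} .\tag{6.2}$$

*Proof.* We use Lemma 3.1(i), (4.2) and (6.1). A bound involving a factor from the last line of (1.4) is understood in $L^2(I_t)$.

*The correction $\mathfrak h$.* By (2.3), $\mathfrak h=\mathfrak n_1+\int_0^y\mathfrak n_2$, so $q\,\partial h$ is needed only in $L^1_y$. Hence
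$$\|\mathfrak h\|_{m+1}\lesssim\|(h,\pi)\|_{m+1,L^\infty}|(h,\pi)|_{m+1}+|q|_{m+1}\|\partial h\|_{m+1}\lesssim\delta_*^2\big(T^{-\frac12-\frac58}+T^{-\frac34-\frac38}\big).$$
Also $\partial\mathfrak h=\mathfrak n=O(\zeta)\pi$, so $\|\partial\mathfrak h\|_m\lesssim\delta_*^2T^{-3/8-1/2}$.

*Coefficients times velocities.* If $\chi$ is $O(\zeta)$ or $\nabla\zeta$, and $v$ is $U$ or $DU$, then
$$\|\chi v\|_{m,H^1}\lesssim|\chi|_{m,L^\infty}\|v\|_{m,H^1}+|\chi|_{m,H^1}\|v\|_{m,L^\infty}\lesssim\delta_*^2T^{-9/8}.\tag{6.3}$$
The same bound holds at order $m+1$, and it controls $\operatorname{Div}F_1$.

The function $\mathfrak n$ of $(y,\zeta)$ vanishes to second order at $\zeta=0$. So by (2.1),
$$\partial G_z=O(\zeta)\big(O(1)DU-u\cdot\nabla\zeta\big)-\partial u\cdot\nabla h-u\cdot\nabla\partial h .$$
As $G_z|_{\Sigma_b}=0$, (6.3) gives $\|G_z\|_{m,H^2}\lesssim\delta_*^2T^{-9/8}$.

*The force $F_0$.* Each of $sU_t$, $\partial h\nabla q$ and $\psi\nabla h$ is at most $C\delta_*^2T^{-1/4-7/8}$ in $\|\cdot\|_m$. Further,
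$$\|r\nabla h\|_m\lesssim\|\pi\|_{m,L^\infty}|h|_{m+1}\lesssim\delta_*^2T^{-9/8},\qquad \|(1+s)u\cdot\nabla U\|_m\lesssim\delta_*^2T^{-2}.$$

*The boundary term.* By (2.1), $\|\partial_tO(\zeta)\|_{m+1,L^\infty}\lesssim\delta_*T^{-1}$. With (4.2), this gives $\|O(\zeta)\|_{\mathbb M^m}\lesssim\delta_*T^{-1/4}$. Also $\|U\|_{\mathbb E^m(I_t)}\lesssim\delta_*T^{-7/8}$. By (2.5) and Lemma 3.4, $\|\mathfrak b\|_{\mathbb B^m(I)}\lesssim\delta_*^2T^{-9/8}$ for every interval $I\subset I_t$.

*The mass flux $G'=su$.* We have
$$\|su\|_{m,H^1}\lesssim\|s\|_{m,H^1}|u|_{m,L^\infty}+|s|_m\|u\|_{m,W^{1,\infty}}\lesssim\delta_*^2T^{-29/24},$$
$$\|su\|_{m,H^2}\lesssim\|s\|_{m,H^2}|u|_{m,L^\infty}+|s|_{m,H^1}\|u\|_{m,W^{1,\infty}}+|s|_{m,L^\infty}\|u\|_{m,H^2}\lesssim\delta_*^2T^{-23/24}.$$
The second bound is not integrable in time. However, (5.1) requires only the geometric mean:
$$\|su\|_{m,[\cdot]}\lesssim\|su\|_{m,H^1}^{1/2}\|su\|_{m,H^2}^{1/2}\lesssim\delta_*^2T^{-13/12}=\delta^2T^{-25/24}.\tag{6.4}$$
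Since $\delta_*^2T^{-9/8}=\delta^2T^{-13/12}$, all the claims follow. ∎

## 7. Global well-posedness: proofs of Theorems 1.2 and 1.3

*Proof of Theorem 1.2.* Assume (4.1). By Lemma 6.1, Proposition 5.1 applies to the pair $(U,\Xi)$ of Section 2.3, with $A\lesssim\varepsilon+\delta^2$.

By (6.2), replacing $(h+\mathfrak h,\,q+g\bar\rho\mathfrak h)$ with $(h,q)$ changes $\mathcal P_7^\circ$ by at most $C\delta^2$. So the nonlinear solution satisfies $\mathcal P_7^\circ\lesssim\varepsilon+\delta^2$. The remaining norm is obtained by integrating (2.2) and using (6.2):
$$\|s(t)\|_{6,H^2}\lesssim\varepsilon+\int_0^t\big(\|u\|_{7,H^2}+\|su\|_{7,H^2}\big)d\tau\lesssim(\varepsilon+\delta^2)T^{1/8}.$$
We have shown that (4.1) implies $\mathcal P_6\le C_0(\varepsilon+\delta^2)$ on $[1,t_*]$, with $C_0\ge1$ independent of $t_*$. By Theorem 1.1 and (2.2), we may also assume $\mathcal P_6(1)\le C_0\varepsilon$.

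Take $\delta=4C_0\varepsilon$, with $\varepsilon$ so small that $4C_0\delta\le1$. Then (4.1) improves to $\mathcal P_6\le\delta/2$. It also implies $E_3(t_*)\le C\delta\le\varepsilon_0$, so Theorem 1.1 extends the solution beyond $t_*$.

By continuity, the solution is global and (4.1) holds for all time. The bound for $E_{N-1}$ follows from Proposition 4.2. The Eulerian bounds follow from (1.4), (4.2) and the relation $S=\bar S(z-h)$. ∎

*Proof of Theorem 1.3.* The horizontal part of the boundary condition in (2.4) is $\mu(\partial u+\nabla w)=\mathfrak b'$. With (2.2) and $h_t=w-u\cdot\nabla h$, it gives on $\Sigma$
$$\partial_t(\partial s-\Delta_xh)=-\mu^{-1}\nabla\cdot\mathfrak b'-\nabla\cdot\partial(su)+\Delta_x(u\cdot\nabla h).$$
By Lemma 6.1, (6.3), (6.4) and the trace inequality, the right side has norm at most $C\varepsilon^2$ in $L^1(0,\infty;L^2(\Sigma))$. Moreover $\Delta_xh\to0$ in $L^2(\Sigma)$.

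Hence, if $C_1$ is large, there is $c_2>0$ such that for large $t$
$$c_2\le\|\partial s\|^2_{L^2(\Sigma)}\lesssim\|s\|_{0,H^1}\|s\|_{0,H^2}.$$
The upper bounds of Theorem 1.2 now force the lower bounds for $j=1,2$. The lower bound for $j=0$ follows from $\|s\|^2_{0,H^1}\lesssim\|s\|_0\|s\|_{0,H^2}$. ∎

## 8. Instability and other geometries

### 8.1. Proof of Theorem 1.4

We use a variational growth rate, as in [14, 17], and a bootstrap argument of Guo–Strauss type [13].

**Step 1: the maximal growth rate.** Let $\chi\ne0$ be a test function supported in $\{\mathcal N^2<0\}$. Consider the field with $h=\partial_{x_1}\chi$, with $\xi_1=-\partial\chi+g\chi/c^2$, and with no other component. It has $q=0$, so $b$ is negative on it by (2.9). Since $|b|\lesssim a$, the number
$$\lambda_*=\sup\{\lambda>0:\ Q_\lambda\text{ takes a negative value on }\mathcal H\}$$
is positive and finite. Fix $0<\lambda_1<\lambda_2<\lambda_*<\lambda_3<\frac32\lambda_1$.

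Suppose that $\Xi$ has zero initial data and solves
$$\mathfrak m(\Xi_{tt},\cdot)+a(\Xi_t,\cdot)+b(\Xi,\cdot)=\mathcal F .\tag{8.1}$$
Then $\tilde\Xi=e^{-\lambda_3t}\Xi$ solves an equation of the same form, with damping $a+2\lambda_3\mathfrak m$ and restoring force $Q_{\lambda_3}\ge(\lambda_3-\lambda_*)a$. Testing it with $\tilde\Xi_t+\beta\tilde\Xi$, for small $\beta>0$, gives
$$\|e^{-\lambda_3\tau}\Xi_t\|_{L^2(0,t;\mathcal H)}\lesssim\|e^{-\lambda_3\tau}\mathcal F\|_{L^2(0,t;\mathcal H')}.\tag{8.2}$$

**Step 2: a growing linear solution.** The form $Q_{\lambda_2}$ takes a negative value on $\mathcal H_k$ for all $k$ in a set of positive measure. For such $k$, the lowest eigenvalue of $Q_\lambda$ relative to $\mathfrak m$ is continuous in $\lambda>0$ and changes sign. So $Q_\lambda(\cdot,\varphi_k)=0$ for some $\lambda=\lambda(k)>\lambda_2$ and some $\varphi_k\ne0$.

For a solution of (8.1) with $\mathcal F=0$ and $\Xi(0)=0$, differentiation in time shows that
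$$\mathfrak m(\Xi_t+\lambda\Xi,\varphi_k)+a(\Xi,\varphi_k)=e^{\lambda t}\,\mathfrak m(\Xi_t(0),\varphi_k).$$
Thus $e^{-\lambda_2t}\Xi_t\notin L^2(0,\infty;\mathcal H_k)$ unless $\mathfrak m(\Xi_t(0),\varphi_k)=0$.

Take a countable dense family of smooth profiles vanishing at $y=0$. One of them produces this growth for a set of $k$ of positive measure. Multiply it by the indicator function of a large ball in $k$, invert the Fourier transform, and take the real or the imaginary part. This gives a field $U_0$ whose linear solution $U^L=\Xi_t$ satisfies $e^{-\lambda_2t}U^L\notin L^2(0,\infty;\mathcal H)$.

Let $F(t)=\|U^L\|_{L^2(0,t;\mathcal H)}$. Then $e^{-\lambda_1t}F(t)$ is unbounded. Hence there are times $t_i\to\infty$ with
$$F(t_i)\to\infty,\qquad F(t)\le F(t_i)e^{\lambda_1(t-t_i)}\quad(0\le t\le t_i).$$

**Step 3: the nonlinear solution.** Let $\delta>0$ be small, and set $\varepsilon_i=\delta/F(t_i)$ and $\omega(t)=\delta e^{\lambda_1(t-t_i)}$. Suppose that the solution with data $(\varepsilon_iU_0,0,0)$ satisfies $E_3\le\delta_0\le\varepsilon_0$ as long as it exists. By Theorem 1.1 it is global, with $Z_3\lesssim1$ on unit intervals.

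Its velocity is locally $L^2$ in time with Lipschitz values, so it has a flow map $\Phi=\mathrm{id}+\Xi$ on $\Omega$. With $v=\Xi_t$, the momentum equation becomes
$$\int_\Omega\bar\rho(v_t+g\mathbf e)\cdot\varphi+\int_\Omega\Big[\mathbb S(Dv\,D\Phi^{-1})-\big(P(\bar\rho/\det D\Phi,\bar S)-p_{\rm atm}\big)I\Big]\operatorname{cof}D\Phi:D\varphi=0 .$$
The terms of order zero cancel. The linear part of the pressure term is
$$\int_\Omega K\operatorname{Div}\Xi\operatorname{Div}\varphi-(\bar p-p_{\rm atm})\big(\operatorname{Div}\Xi\operatorname{Div}\varphi-\operatorname{tr}(D\Xi\,D\varphi)\big).$$
After integration by parts it equals
$$\int_\Omega K\operatorname{Div}\Xi\operatorname{Div}\varphi-g\bar\rho(\varphi_z\nabla\cdot\Xi'+\Xi_z\nabla\cdot\varphi')=b(\Xi,\varphi).$$
So, as long as $\|D\Xi\|_\infty$ is small, (8.1) holds with
$$\|\mathcal F\|_{\mathcal H'}\lesssim\|D\Xi\|_\infty(\|\Xi\|_{\mathcal H}+\|v\|_{\mathcal H}).$$

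Consider the maximal interval in $[0,t_i]$, starting at $0$, on which $\|D\Xi\|_\infty$ stays below a small fixed constant and $\|v\|_{L^2(0,t;\mathcal H)}\le2\omega(t)$. On it, the $L^2$ and $L^\infty$ norms of $Dv$ are comparable to those of $DU$. Agmon's and Hölder's inequalities give
$$\|DU\|_\infty\lesssim\|DU\|_0^{1/2}\|DU\|_{3,H^1}^{1/2}.$$
Summing over unit time intervals, we get $\|D\Xi\|_\infty\lesssim\omega^{1/2}$ and $\|\Xi\|_{\mathcal H}\lesssim\omega$. Since $\frac32\lambda_1>\lambda_3$, estimate (8.2) yields
$$\|v-\varepsilon_iU^L\|_{L^2(0,t;\mathcal H)}\lesssim\omega(t)^{3/2}.$$

For small $\delta$, independent of $i$, the interval is therefore all of $[0,t_i]$, and $\|v\|_{L^2(0,t_i;\mathcal H)}\ge\delta/2$. On the other hand, $\|v\|_{L^2(0,t_i-\tau_0;\mathcal H)}\le\delta/4$ for $\tau_0=\lambda_1^{-1}\log8$. Hence $E_3(t)\ge c_3\delta$ for some $t\in[t_i-\tau_0,t_i]$, with $c_3>0$ independent of $i$ and $\delta_0$. This is a contradiction if $\delta_0<c_3\delta$. ∎

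### 8.2. Proof of Theorem 1.5

**Periodic layers.** Integrals in $k$ become sums. Only the mode $k=0$ in Section 5 is new. For it, $s=0$ and $u$ solves a decoupled heat equation, so $\xi$ can be discarded. Then $\mathsf x\sim\|h\|_{H^1}$, and Step 1 of Lemma 5.1 gives $\mathsf x\lesssim d_0$ for $|\lambda|\le1$. Together with Step 4, this proves all the bounds of that lemma with $\ell=|\lambda|^{-1/4}$. Hence (5.4) holds with $\ell_t=t^{1/4}$, and the rest of the proof is unchanged.

**A rigid top.** Take $\mathcal H=H^1_0(\Omega)$. Now $h=0$ on both walls. All integrals over $\Sigma$ disappear, and so do $\mathfrak b$ and the need for (2.5). The test function of Lemma 3.3 already lies in $H^1_0$.

The only other change is in Section 2.3, where $\Xi$ must vanish on the top. Set
$$\bar{\mathfrak n}=\int_0^1\mathfrak n\,dy=\int_0^1\mathfrak n_2\,dy,\qquad \mathfrak h=\int_0^y(\mathfrak n-\bar{\mathfrak n})\,dy' .$$
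Then $-K\operatorname{Div}\Xi=\pi+K\bar{\mathfrak n}$, and $f$ acquires the additional term $D(K\bar{\mathfrak n})$.

The function $\bar{\mathfrak n}$ does not depend on $y$. The first estimate in the proof of Lemma 6.1 gives $\|\bar{\mathfrak n}\|_{m+1}\lesssim\delta^2T^{-13/12}$, and $\bar{\mathfrak n}_t$ inherits the bound (6.3) from $\mathfrak n_t$. So Lemma 6.1 still holds, and the correction $K\bar{\mathfrak n}$ changes $\mathcal P_7^\circ$ by at most $C\delta^2$. The proof of Theorem 1.2 and Section 8.1 now apply as written, with $p_{\rm atm}$ read as $\bar p(1)$. ∎
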